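\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}
\def\F{\mathbf{F}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\CC{\mathcal{C}}
\def\OO{\mathcal{O}}
\def\W{\mathcal{W}}
\def\LL{\mathcal{L}}
\def\s{\mathfrak{s}}
\def\la{\lambda}
\def\ep{\varepsilon}
\def\disc{\mathrm{disc}}
\def\re{\mathrm{Re}\,}
\def\dem{\noindent{\em Proof: }}
\def\qed{\hfill$\square$\medskip}

\title{Wave packets in the Schwartz space of an arbitrary $p$-adic homogeneous space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
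For any algebraic subgroup $H$ of a reductive $p$-adic group $G$, we construct families of tempered eigenfunctions on $H\backslash G$ parametrized by compact tori. Their wave packets lie in the Schwartz space and span it. In particular, relative discrete series come in toric families. On a symmetric space, we show that a wave packet of any family of type I is a Schwartz function if and only if it is square integrable.
\end{abstract}

\section{Introduction}
Let $\F$ be a nonarchimedean local field, $\underline G$ a connected reductive $\F$-group and $\underline H$ a closed $\F$-subgroup, with groups of rational points $G$ and $H$. A wave packet on $H\backslash G$ is the integral, against a smooth amplitude, of a family of tempered functions parametrized by a compact torus. For symmetric $H$, Delorme and Harinck (\cite{DH}, Theorem 4.6) proved that wave packets belong to the Schwartz space when the family is of type II', which is a condition on all its constant terms.

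Our main result (Theorem \ref{main}) is a wave packet theorem in characteristic zero with {\em no hypothesis on $\underline H$}. This group need not be spherical, reductive or unimodular, and $\underline G$ need not be split. For each compact open subgroup $J$, we construct families of $J$-invariant tempered eigenfunctions over finitely many compact tori. Their wave packets are Schwartz functions, and every $J$-invariant Schwartz function is a finite sum of them. Decay of order $k$ requires $k$ square integrable derivatives of the amplitude, and this number cannot be lowered.

It follows that the discrete spectrum consists of toric families (Corollary \ref{ds}), as predicted for spherical varieties by the Discrete Series Conjecture of Sakellaridis and Venkatesh (\cite{SV}, 9.4.6). For wavefront spherical varieties we also show that the normalized wave packet maps, or Bernstein maps, and their adjoints preserve Schwartz spaces (Theorem \ref{bern}).

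We then return to symmetric spaces, in any characteristic other than 2, and replace type II' by a necessary and sufficient condition. For an arbitrary family of type I and an arbitrary smooth amplitude, the wave packet is a Schwartz function if and only if it is square integrable, and this can be tested on individual rays (Theorem \ref{crit}).

The theory of wave packets goes back to Harish-Chandra \cite{HC}; see \cite{BaCD} for real symmetric spaces and \cite{W} for $p$-adic groups. The closest earlier work is that of Delorme, Harinck and Sakellaridis \cite{DHS}, which rests on the Plancherel formulas of \cite{SV} and \cite{D}. They describe the Schwartz space of symmetric spaces and, for split $G$, of wavefront spherical varieties which are strongly factorizable and satisfy two further conditions. Factorizability provides the tori there, because discrete series can be twisted by characters of Levi subgroups. In general the tori have to be found. For real spherical spaces, the rigidity of the real parts of infinitesimal characters of twisted discrete series was proved in \cite{KKOS}, by a different method.

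We find the tori without any theory of asymptotics. Denef's theorem on $p$-adic integrals (\cite{De}, see also \cite{CGH}) implies that the moments of the spectral measures of the Bernstein center are piecewise exponential polynomials. Positivity then forces these measures to have smooth densities on finitely many compact tori. The general definition of the Schwartz space follows Bernstein \cite{B2}. The compact forms of cosets that we use appear in the residue calculus for affine Hecke algebras (cf. \cite{O}). The exclusion of linear poles by integrability is an argument used in \cite{DHS}.

We do not compute the tori or the densities. Our use of Denef's theorem confines Sections 2 to 5 to characteristic zero.

\section{The Schwartz space and constructible functions}

\noindent{\bf 2.1. Notation.}

\smallskip\noindent
Until the end of Section 5, $\F$ has characteristic zero. Its ring of integers is $\OO$, $\varpi$ is a uniformizer and $q$ is the order of the residue field. Fix an embedding $\underline G\subset GL_n$. Let $\Vert g\Vert$ be the largest absolute value of an entry of $g$ or $g^{-1}$, and put $J_m=G\cap(1+\varpi^mM_n(\OO))$.

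The group $G$ has finitely many orbits in $(\underline H\backslash\underline G)(\F)$, all open. Let $X$ be a union of some of them, for instance $H\backslash G$, and let $x_1,\dots,x_s$ be representatives. Put
$$r(x)=\min\{\log_q\Vert g\Vert \mid x=x_ig \text{ for some } i\}\in\N .$$
The sets $\{r\le R\}$ are compact, and $|r(xg)-r(x)|\le\log_q\Vert g\Vert$. Let $L^2(X)$ be the unitary representation of $G$ on square integrable half-densities. For $k\in\R$ put
$$\Vert f\Vert_k=\Vert(1+r)^kf\Vert_{L^2(X)}.$$
If $J$ is a compact open subgroup, $\CC(X)^J$ is the Fr\'echet space of $J$-invariant $f$ for which all these norms are finite. The Schwartz space $\CC(X)$ is the inductive limit of the $\CC(X)^J$. A $J$-invariant $f$ is called tempered if $\Vert f\Vert_{-k}<\infty$ for some $k$. Elements of $C_c^\infty(G)$ act boundedly for each norm $\Vert\cdot\Vert_k$.

Let $\Pi_{\le R}$ and $\Pi_{>R}$ be the multiplications by the characteristic functions of $\{r\le R\}$ and $\{r>R\}$. For fixed $k>0$ and $B\geq 1$,
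\begin{equation}\label{tails}
\Vert f\Vert_k^2\asymp\Vert f\Vert_0^2+\sum_{R\ge1}R^{2k-1}\Vert\Pi_{>BR}f\Vert_0^2 .
\end{equation}

\noindent{\bf 2.2. A measure on $X$.}

\smallskip\noindent
The image of $\mathrm{Lie}(G)\cap M_n(\OO)$ in the tangent space at $x\in X$ is a lattice. Let $dx$ be the density which gives volume one to these lattices. It is invariant under $J_m$, $m\geq1$. We use it to identify half-densities with functions, so that
$$(gf)(x)=j(x,g)^{1/2}f(xg),\qquad j(x,g)\in q^{\Z}.$$
Let $m$ be large. For every algebraic subgroup $S$ of $GL_n(\F)$, the exponential maps $\mathrm{Lie}(S)\cap\varpi^mM_n(\OO)$ bijectively onto $S\cap(1+\varpi^mM_n(\OO))$, and its Jacobian is a unit. Applying this to $G$ and to the stabilizer of $x$, we find $\mathrm{vol}(xJ_m)=q^{-m\dim X}$ for all $x$.

Unless otherwise stated, $J=J_m$ with $m$ large, and $dx$ is rescaled so that all $J$-orbits have volume one. The characteristic functions $1_x$ of the orbits $xJ$ form an orthonormal basis of $L^2(X)^J$. The matrix of an operator $K$ is $K(x,y)=(K1_y)(x)$. Sums over $X/J$ are integrals over $X$.

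\medskip
\noindent{\bf 2.3. Constructible functions.}

\smallskip\noindent
An exponential polynomial on $\Z^a$ is a finite sum of products of a polynomial and a homomorphism $\Z^a\to\C^\times$. An integer $N\ge1$ and finitely many integral affine forms $L_j$ divide $\Z^a$ into {\em cells}. A cell is obtained by prescribing a class modulo $N\Z^a$ and the sign ($+$, $0$ or $-$) of each $L_j$. Finite unions of cells are called Presburger sets.

Consider subsets of products of copies of $\Z$ and of sets of $\F$-points of varieties. Such a subset is {\em definable} if it is given, in affine charts, by a first order formula built from the field operations, constants, the valuation, and the addition and order of $\Z$. A map is definable if its graph is. Examples are $X$, $J$, the action of $G$, the functions $r$ and $\log_qj$, and, for fixed $N\geq 1$, the set
\begin{equation}\label{ac}
\{(b,n)\in\F^\times\times\Z\mid b\in\varpi^n(1+\varpi^N\OO)\}.
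\end{equation}

\begin{Definition}
A function on $\Z^a$ is constructible if, for some division into cells, it agrees on each cell with an exponential polynomial. A function on a definable set $Y$ is constructible if it equals $g\circ\alpha$, where $\alpha:Y\to\Z^a$ is definable and $g$ is constructible on $\Z^a$.
\end{Definition}
This is the class of \cite{De} and \cite{CGH}, enlarged by allowing exponentials with any complex base. It is stable under sums, products, complex conjugation and definable substitutions. The elementary facts that we need about constructible functions on lattices are proved in the Appendix.

\begin{Lemma}\label{stable}
(i) A constructible function on $Y\times\Z^a$ can be written $g(\gamma(y),n)$, where $\gamma:Y\to\Z^b$ is definable and $g$ is a constructible function on $\Z^b\times\Z^a$ which vanishes outside $\gamma(Y)\times\Z^a$. In particular the two definitions agree on $\Z^a$.\\
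(ii) Summation over $\Z^a$ and integration over $G$ or $X$ preserve constructibility, provided that they converge absolutely for all values of the other variables.
\end{Lemma}
\dem
(i) Quantifiers over $\F$ can be eliminated (cf. \cite{Pa} and \cite{CGH}, Section 3). So a formula in $(y,n)$ involves the field coordinates of $y$ only through the valuations of finitely many polynomials and the truth values of finitely many conditions on these coordinates. Let $\gamma(y)$ list these data and the integer coordinates of $y$. Then $\gamma(Y)$ is a Presburger set, and a given definable map from $Y\times\Z^a$ to a lattice is a map of $(\gamma(y),n)$ with Presburger graph. Such a map is affine on the cells of some division. This gives (i).

(ii) For sums, use (i) and Lemma \ref{sum} (i). For integrals, write the integrand as $g(\alpha(y,z))$. After adding $r(z)$ or $\log_q\Vert z\Vert$ to the components of $\alpha$, the sets $\{z\mid\alpha(y,z)=n\}$ have finite volume $v(y,n)$. The volume of a definable family of sets is a constructible function of the parameters, by Denef's theorem (\cite{De}; \cite{CGH}, Theorem 3.1.1, applied in \'etale charts). The integral equals $\sum_ng(n)v(y,n)$. \qed

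\begin{Lemma}\label{op}
Let $X'$ be a second space of the same kind as $X$. Let $K_\la:L^2(X')^J\to L^2(X)^J$, $\la\in\Z^d$, be bounded operators such that $K_\la(x,y)$ is constructible in $(\la,x,y)$. There are $A,B\geq1$ such that
\begin{equation}\label{offdiag}
\Vert\Pi_{>BR}K_\la\Pi_{\le R}\Vert\le Ae^{-R}\quad\text{for all integers }R\ge|\la| .
\end{equation}
In particular each $K_\la$ is bounded for each norm $\Vert\cdot\Vert_k$, $k\ge0$.
\end{Lemma}
\dem
Let $h(\la,R,l)$ be the sum of $|K_\la(x,y)|^2$ over the orbits with $r(x)>l$ and $r(y)\le R$. Only finitely many $y$ occur, and each column is square summable. So $h$ is finite, constructible, and tends to $0$ as $l\to\infty$. By Lemma \ref{sum} (ii), $h\le Ae^{A(|\la|+R)-\ep l}$ for some $A,\ep>0$. This gives (\ref{offdiag}). Hence
$$\Vert\Pi_{>BR}K_\la f\Vert_0\le\Vert K_\la\Vert\,\Vert\Pi_{>R}f\Vert_0+Ae^{-R}\Vert f\Vert_0,$$
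and (\ref{tails}) gives the last assertion. \qed

\section{Families of tempered functions on $X$}

\noindent{\bf 3.1. Spectral measures of the Bernstein center.}

\smallskip\noindent
We use the following results of \cite{B1}. Only finitely many inertial classes contain representations with nonzero $J$-fixed vectors. Let $\s=[M,\tau]$ be one of them, with $\tau$ an irreducible unitary cuspidal representation of the Levi subgroup $M$. The unramified characters of $M$ form a complex torus $T=T_\s=\mathrm{Hom}(\Lambda,\C^\times)$, where $\Lambda=M/M^1$. We write $[\la]$ for the function $t\mapsto t(\la)$. The pairs $(w,\chi)$ with $w\in N_G(M)/M$, $\chi\in T$ and $w\tau\simeq\tau\otimes\chi$ form a finite group $\Gamma$, which acts on $T$ by $t\mapsto\chi\cdot wt$. These $\chi$ are unitary. The factor of the Bernstein center attached to $\s$ is $\C[T]^\Gamma$. Its element $z$ acts by $z(t)$ on irreducible representations with cuspidal support $(M,\tau\otimes t)$, and by zero on the other inertial classes. A finitely generated representation on which the center acts by a character has finite length.

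Give $\Lambda\otimes\R$ a Euclidean norm invariant under $N_G(M)$, and define the linear form $\re t$ by $|t(\la)|=e^{\langle\re t,\la\rangle}$. For $h=\sum h_\la[\la]\in\C[T]$ and $\rho\geq0$ put
$$h^*=\sum\overline{h_\la}\,[-\la],\qquad |h|_\rho=\sum|h_\la|e^{\rho|\la|}.$$
The norm $|\cdot|_\rho$ is submultiplicative and is preserved by $*$ and by $\Gamma$.

An element $z\in\C[T]^\Gamma$ acts on $L^2(X)^J$ through a $J$-biinvariant function in $C_c^\infty(G)$, hence boundedly. Its adjoint is $z^*$, because the Hermitian dual of $\tau\otimes t$ is $\tau\otimes\bar t^{-1}$. The spectral theorem gives a projection valued measure on a compact subset of $T/\Gamma$. Lifting it, we get $\Gamma$-invariant measures $\mu_{f,f'}$ on $T$ such that
$$\langle zf,f'\rangle=\int_Tz\,d\mu_{f,f'},\qquad z\in\C[T]^\Gamma,\quad f,f'\in L^2(X)^J.$$
They are carried by a compact set on which $z^*=\bar z$ for all $z\in\C[T]^\Gamma$. The measure $\mu_{f,f}$ is positive. The measure $\mu_{f,f'}$ is absolutely continuous with respect to $\mu_{f,f}$, and its total variation is at most $\Vert f\Vert_0\Vert f'\Vert_0$. We abbreviate $\mu_{1_y,1_x}$ to $\mu_{x,y}$. If $z_\la$ is the average of $[\la]$ over $\Gamma$, then
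\begin{equation}\label{mom}
\int_Tt(\la)\,d\mu_{x,y}(t)=(z_\la1_y)(x).
\end{equation}

\begin{Proposition}\label{moments}
The function (\ref{mom}) is constructible on $\Lambda\times X\times X$.
\end{Proposition}
\dem
Let $\zeta_\la\in C_c^\infty(G)$ be the product of $z_\la$ and the idempotent $e_J$ of $J$. Then
$$(z_\la1_y)(x)=\int_G\zeta_\la(g)\,j(x,g)^{1/2}\,1_y(xg)\,dg .$$
By Lemma \ref{stable} it suffices to show that $\zeta_\la(g^{-1})$ is constructible on $\Lambda\times G$.

By the Cartan decomposition, $G$ is a finite union of sets $\bigcup_{n\in\N^l}Jg_1a^ng_2J$. Here $a^n=a_1^{n_1}\cdots a_l^{n_l}$, and the $a_i$ are the values at $\varpi$ of antidominant cocharacters of a maximal split torus. The relation $g\in Jg_1a^ng_2J$ between $g$ and $n$ is definable, by (\ref{ac}) with $N$ large. We can therefore attach to $g$, definably, the first of these sets which contains it and the lexicographically least $n$. It remains to show that $\zeta_\la((g_1a^ng_2)^{-1})$ is constructible in $(\la,n)$.

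By the Plancherel formula for $G$ (\cite{W}, Th\'eor\`emes VIII.1.1 and VIII.1.2), this function is a finite sum of terms
\begin{equation}\label{planch}
\int_{\T}z_\la(\pi_\chi)\,u_\chi(n)\,m(\chi)\,d\chi,\qquad u_\chi(n)=\mathrm{tr}\big(\pi_\chi(g_1a^ng_2)\pi_\chi(e_J)\big).
\end{equation}
Here $\T$ is the torus of unitary unramified characters of a Levi subgroup, and $\pi_\chi$ is induced from the twist by $\chi$ of a fixed discrete series. We write $\chi\mapsto\chi^k$ for the characters of $\T$ and examine the three factors.

The scalar $z_\la(\pi_\chi)$ is either identically zero or of the form $|\Gamma|^{-1}\sum_\gamma t_\gamma(\la)\chi^{k_\gamma(\la)}$, with $t_\gamma\in T$ and $k_\gamma$ linear.

By the product formula (\cite{W}, Lemme V.2.1), the Plancherel density $m$ is a product of rational functions, each of a single $\chi^k$, without poles on the unit circle. The Fourier coefficients of each factor are constructible, by partial fractions. So are those of $m$, by Lemma \ref{stable} (ii).

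The function $u_\chi(n)$ is a Laurent polynomial in $\chi$. It is a sum of coefficients of $\pi_\chi(a^n)$ between vectors fixed by a compact open subgroup $J'$. We choose $J'$ independent of $\chi$ and with Iwahori factorizations. The operators $T_i=\pi_\chi(e_{J'}a_ie_{J'})$ on the $J'$-fixed vectors commute, and $\pi_\chi(e_{J'}a^ne_{J'})=\prod T_i^{n_i}$. The nonzero eigenvalues of $T_i$ are eigenvalues of $a_i$ on the unnormalized Jacquet module along the parabolic subgroup defined by $a_i$ (\cite{Ca}, Section 4.1). By the geometric lemma (cf. \cite{W}, I.3), they belong to a fixed finite list of monomials $c\chi^k$. The dimension of the space of $J'$-fixed vectors does not depend on $\chi$. Hence $u_\chi$ satisfies the hypothesis of Lemma \ref{rec}, and $\int\chi^ku_\chi(n)\,d\chi$ is constructible in $(k,n)$.

Expanding $m$ in its Fourier series, we conclude from Lemma \ref{stable} (ii) that (\ref{planch}) is constructible. \qed

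\noindent{\bf 3.2. Decomposition along cosets.}

\smallskip\noindent
A {\em coset} is a translate $C$ of a connected subtorus of $T$. The real parts of its elements form an affine space. Let $\nu_C$ be the point of least norm in this space, and put
$$C_u=\{t\in C\mid\re t=\nu_C\}.$$
This is a translate of a compact torus. Let $d_Ct$ be its invariant probability measure. The $\la$ for which $[\la]$ is constant on $C$ form a direct summand of $\Lambda$, and we fix a complement $\Lambda_C$. The $[\la]$, $\la\in\Lambda_C$, are a basis of $\C[C]$.

A {\em binomial} is a function $[\la]-c$ with $c\in\C^\times$. A family of smooth functions $h_y$ on $C_u$, indexed by a definable set, is said to have {\em constructible moments} if $\hat h_y(\la)=\int t(\la)h_y(t)\,d_Ct$ is constructible in $(\la,y)$. It is enough to check this for $\la\in\Lambda_C$.

\begin{Lemma}\label{div}
Let $h_y$ be smooth functions on $C_u$, and let $p$ be a product of binomials which is not identically zero on $C$. If $ph_y$ has constructible moments, so has $h_y$.
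\end{Lemma}
\dem
We may assume that $p=[v]-c$ with $v\in\Lambda_C$ nonzero. Then $b_y(\la)=\hat h_y(\la+v)-c\hat h_y(\la)$ is constructible. Put $\kappa=e^{\langle\nu_C,v\rangle}$. The sequence $\kappa^{-i}\hat h_y(\la+iv)$, $i\in\Z$, is rapidly decreasing. Hence $\hat h_y(\la)$ equals
$$-\sum_{i\ge0}c^{-i-1}b_y(\la+iv)\ \text{ if }|c|\ge\kappa,\qquad\sum_{i\ge1}c^{i-1}b_y(\la-iv)\ \text{ if }|c|<\kappa .$$
The series converge absolutely, so Lemma \ref{stable} (ii) applies. \qed

\begin{Proposition}\label{toric}
There is a finite set $\LL_\s$ of cosets in $T$ such that, for all $x,y\in X$,
$$\mu_{x,y}=\sum_{C\in\LL_\s}E_C(t;x,y)\,d_Ct .$$
Here $E_C(\cdot\,;x,y)$ is a rational function on $C$ which is regular on $C_u$, and these functions have constructible moments.
\end{Proposition}
\dem
We prove the following by descending induction on $d$: there is a $\Gamma$-stable finite union $Y$ of cosets of dimension at most $d$, independent of $x$ and $y$, such that the restriction of $\mu_{x,y}$ to $T\setminus Y$ has the stated form. For $d=\dim T$ take $Y=T$. The case $d=-1$ is the Proposition.

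Assume the assertion for some $d\geq0$. Let $\mu'_{x,y}$ be the restriction of $\mu_{x,y}$ to $Y$. It is $\Gamma$-invariant, and $\int t(\la)\,d\mu'_{x,y}$ is constructible by Proposition \ref{moments} and the induction hypothesis. Let $C$ be an irreducible component of $Y$ of dimension $d$.

\smallskip\noindent{\bf Clearing denominators.}
Choose a product $p_1$ of binomials which vanishes on the other components of $Y$ and not identically on $C$. The measure $p_1\mu'_{x,y}$ is carried by $C$. By Lemma \ref{stable} (i) and Lemma \ref{den}, there is a product $p_2$ of binomials $[v]-c$, with $0\ne v\in\Lambda_C$, such that for $p=p_1p_2$ and all $x,y$ the function
$$\ell_{x,y}(\la)=\int t(\la)p(t)\,d\mu'_{x,y}(t),\qquad\la\in\Lambda_C,$$
has finite support. Put $Q_{x,y}=\sum_{\la\in\Lambda_C}\ell_{x,y}(\la)[-\la]$. Then
\begin{equation}\label{poly}
\int_Thp\,d\mu'_{x,y}=\int_{C_u}hQ_{x,y}\,d_Ct,\qquad h\in\C[T].
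\end{equation}
Indeed, both sides depend only on the restriction of $h$ to $C$, and they agree for $h=[\la]$, $\la\in\Lambda_C$.

\smallskip\noindent{\bf Location of the support.}
We claim that $p\mu'_{x,y}$ is carried by $C_u$. By absolute continuity it suffices to treat the positive measure $\mu'=\mu'_{y,y}$. Let $t_0$ be a point of its support with $p(t_0)\ne0$. Then $t_0\in C$. Put $\rho=|\nu_C|$.

Let $I$ be the set of $P\in\C[T]$ for which the linear form $h\mapsto\int hP\,d\mu'$ is bounded for the norm $|\cdot|_\rho$. It is a $\Gamma$-stable ideal, and it contains $p$ by (\ref{poly}). A generic linear combination of the $\Gamma$-translates of $p$ has no zero on $\Gamma t_0$. The product of the translates of this combination is a $\Gamma$-invariant element $z\in I$ with $z(t_0)\ne0$. For $g\in\C[T]^\Gamma$ and $n\ge1$,
$$\int|g|^{2n}|z|^2\,d\mu'=\int z^*(gg^*)^n\,z\,d\mu'\le c\,|g|_\rho^{2n},$$
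with $c$ independent of $n$. Letting $n\to\infty$ gives $|g(t_0)|\le|g|_\rho$. For $g=z_{n\la}$ this reads
$$\Big|\sum_{\gamma\in\Gamma}(\gamma t_0)(\la)^n\Big|\le|\Gamma|\,e^{n\rho|\la|},\qquad n\in\N .$$
So the function $u\mapsto\sum_\gamma(1-u\,(\gamma t_0)(\la))^{-1}$ has no pole in the disc $|u|<e^{-\rho|\la|}$. Its poles cannot cancel, hence $|t_0(\la)|\le e^{\rho|\la|}$ for all $\la\in\Lambda$. Thus $|\re t_0|\le|\nu_C|$. As $t_0\in C$, this forces $\re t_0=\nu_C$, which proves the claim.

\smallskip\noindent{\bf Regularity of the density.}
A measure on $C_u$ is determined by its Fourier coefficients, so (\ref{poly}) now gives $p\mu'_{x,y}=Q_{x,y}\,d_Ct$. On $C\cap\{p\ne0\}$ we therefore have $\mu'_{x,y}=E_C\,d_Ct$, where $E_C=Q_{x,y}/p$. In particular $E_C$ is integrable on $C_u$.

On $C$, the polynomial $p$ is a unit times a product of binomials $[v]-c$ with $v$ primitive in $\Lambda_C$. The zero set of such a binomial is an irreducible hypersurface of $C$. If it meets $C_u$, the intersection is a real hypersurface of $C_u$ which is Zariski dense in it. A pole of $E_C$ along it would contradict integrability. So $E_C$ is regular on $C_u$. It has constructible moments by Lemma \ref{div}.

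Finally, let $Y'$ be the union of the components of $Y$ of dimension less than $d$ and of the $\Gamma$-translates of the sets $C\cap\{p=0\}$, for all $C$ as above. It is a $\Gamma$-stable finite union of cosets of dimension less than $d$, and it is negligible for each of these $d_Ct$. The restriction of $\mu_{x,y}$ to $Y\setminus Y'$ is therefore $\sum_CE_C\,d_Ct$. This proves the assertion for $d-1$. \qed

\noindent{\bf 3.3. Temperedness.}

\smallskip\noindent
Fix $C\in\LL_\s$, of dimension $d$. For compactly supported $f\in L^2(X)^J$ put
$$(E_C(t)f)(x)=\sum_{y\in X/J}E_C(t;x,y)f(y),\qquad t\in C_u .$$
Let $C^\circ$ be the complement in $C_u$ of the cosets of $\LL_\s$ which do not contain $C$. It has measure one for $d_Ct$, and measure zero for $d_{C'}t$ if $C'\ne C$. So, for compactly supported $f$ and $f'$, the function $\langle E_C(t)f,f'\rangle$ is the density of $\mu_{f,f'}$ on $C^\circ$. It is continuous in $t$, and hence inherits the properties of the spectral measures at every $t\in C_u$. That is, $E_C(t)$ commutes with the Hecke algebra of $J$, and
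\begin{equation}\label{eigen}
\langle E_C(t)f,f\rangle\ge0,\qquad zE_C(t)f=z(t)E_C(t)f,\quad z\in\C[T]^\Gamma .
\end{equation}
For a bounded Borel function $\psi$ on $C_u$, define an operator $K_\psi$ on $L^2(X)^J$ by
$$\langle K_\psi f,f'\rangle=\int_{C^\circ}\psi\,d\mu_{f,f'} .$$
Its norm is at most $\sup|\psi|$. The functions $\psi_\la(t)=t(\la)/|t(\la)|$, $\la\in\Lambda_C$, form an orthonormal basis of $L^2(C_u)$. Put $K_\la=K_{\psi_\la}$. Then $\Vert K_\la\Vert\le1$, and $K_\la(x,y)$ is constructible in $(\la,x,y)$ by Proposition \ref{toric}.

\begin{Proposition}\label{temp}
Let $D$ be an invariant differential operator of order $o$ on $C_u$, and let $k=d+o+1$. There is $c>0$ such that $\Vert DE_C(t)f\Vert_{-k}\le c\Vert f\Vert_k$ for all $t\in C_u$ and all compactly supported $f\in L^2(X)^J$.
\end{Proposition}
\dem
Identify $\Lambda_C$ with $\Z^d$. Let $h(R,l)$ be the sum of $|K_\la(x,y)|^2$ over $r(x)\le R$, $r(y)\le R$ and $\max|\la_i|=l$. It is constructible. It tends to $0$ as $l\to\infty$, because $E_C(\cdot\,;x,y)$ is smooth. By Lemma \ref{sum} (ii), there are $A,\ep>0$ with
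$$\Vert\Pi_{\le R}K_\la\Pi_{\le R}\Vert\le\min(1,Ae^{AR-\ep|\la|}).$$
Since $E_C(t;x,y)=\sum_\la K_\la(x,y)\overline{\psi_\la(t)}$, summation over $\la$ gives
$$\Vert\Pi_{\le R}\,DE_C(t)\,\Pi_{\le R}\Vert\le c_1(1+R)^{d+o}.$$
Let $f_n$ be the restriction of $f$ to $\{r=n\}$. For compactly supported $f'$, the Cauchy--Schwarz inequality gives
$$|\langle DE_C(t)f,f'\rangle|\le c_1\sum_{n,n'}(1+n)^{d+o}(1+n')^{d+o}\Vert f_n\Vert_0\Vert f'_{n'}\Vert_0\le c\Vert f\Vert_k\Vert f'\Vert_k .$$
\qed

\section{Wave packets in the Schwartz space}

\noindent{\bf 4.1. The main theorem.}

\smallskip\noindent
For $\psi=\sum_{\la\in\Lambda_C}c_\la\psi_\la$, the Sobolev norm is $\Vert\psi\Vert_{H^k}=(\sum(1+|\la|)^{2k}|c_\la|^2)^{1/2}$.

\begin{Theorem}\label{main}
Let $\F$ have characteristic zero, let $\underline H$ be any closed $\F$-subgroup of $\underline G$, and let $X$ be a union of $G$-orbits in $(\underline H\backslash\underline G)(\F)$. Let $J$ be any compact open subgroup of $G$. There are a finite set $\LL$ of cosets in the tori $T_\s$ and linear maps $E_C(t)$, for $C\in\LL$ and $t\in C_u$, from $\CC(X)^J$ to the $J$-invariant tempered functions, with the following properties. We write $d=\dim C$.

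\noindent(i) The maps $E_C(t)$ commute with the Hecke algebra of $J$. For $f\in\CC(X)^J$, the family $E_C(t)f$ is smooth in $t$, and it satisfies (\ref{eigen}) and the bounds of Proposition \ref{temp}. It is rational in $t$ if $f$ has compact support.

\noindent(ii) For $f\in\CC(X)^J$ and $\psi\in C^\infty(C_u)$, the wave packet
$$\W^C_{\psi,f}=\int_{C_u}\psi(t)\,E_C(t)f\,d_Ct$$
belongs to $\CC(X)^J$. For each real $k\ge0$ there is $c_k>0$, independent of $\psi$ and $f$, such that
\begin{equation}\label{sob}
\Vert\W^C_{\psi,f}\Vert_k\le c_k\big(\Vert\psi\Vert_{H^k}\Vert f\Vert_{d+1}+\Vert\psi\Vert_{L^2}\Vert f\Vert_{k+d+1}\big).
\end{equation}
More generally, $\varphi\mapsto\int E_C(t)\varphi(t)\,d_Ct$ maps $C^\infty(C_u,\CC(X)^J)$ continuously to $\CC(X)^J$.

\noindent(iii) Every $f\in\CC(X)^J$ is a finite sum of wave packets: $f=\sum_{C\in\LL}\W^C_{1,f}$.
\end{Theorem}
\dem
It suffices to treat $J=J_m$ with $m$ large. The general case follows by restriction, since the $E_C(t)$ commute with the Hecke algebra of $J_m$. Let $\LL$ be the disjoint union of the $\LL_\s$. Compactly supported functions are dense in $\CC(X)^J$. By Proposition \ref{temp}, the $E_C(t)$ extend to $\CC(X)^J$, they satisfy (i), and $\W^C_{\psi,f}=K_\psi f$. Assertion (iii) follows from Proposition \ref{toric}, because the total masses of the $\mu_{f,f'}$, summed over $\s$, give $\langle f,f'\rangle$.

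We prove (ii). Since $E_C(t)$ is positive,
$$|\langle K_\psi f,f'\rangle|^2\le\int|\psi|^2\langle E_C(t)f,f\rangle\,d_Ct\ \int\langle E_C(t)f',f'\rangle\,d_Ct .$$
The last integral is at most $\Vert f'\Vert_0^2$. By Proposition \ref{temp},
\begin{equation}\label{l2}
\Vert K_\psi f\Vert_0\le c\Vert\psi\Vert_{L^2}\Vert f\Vert_{d+1}.
\end{equation}
This is the case $k=0$. For an integer $R\geq1$, let $\psi^R$ be the part of the Fourier series of $\psi$ with $|\la|\le R$. Write
$$K_\psi f=K_{\psi-\psi^R}f+K_{\psi^R}\Pi_{>R}f+K_{\psi^R}\Pi_{\le R}f .$$
Apply (\ref{l2}) to the first two terms and Lemma \ref{op} to the third. We find that $\Vert\Pi_{>BR}K_\psi f\Vert_0$ is at most a constant times
$$\Vert\psi-\psi^R\Vert_{L^2}\Vert f\Vert_{d+1}+\Vert\psi\Vert_{L^2}\Vert\Pi_{>R}f\Vert_{d+1}+R^de^{-R}\Vert\psi\Vert_{L^2}\Vert f\Vert_0 .$$
Square, multiply by $R^{2k-1}$ and sum over $R$. By (\ref{tails}) and its analogue for Fourier coefficients, we obtain (\ref{sob}).

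Finally, a smooth $\varphi$ can be written $\sum\psi_\la f_\la$, where $\Vert f_\la\Vert_k$ is rapidly decreasing in $\la$ for every $k$. Applying (\ref{sob}) to each term gives the last assertion of (ii). \qed

\begin{Remark}{\rm
The Sobolev exponent in (\ref{sob}) cannot be lowered in general. For $X=G=\F^\times$ and $f$ the characteristic function of $\OO^\times$, the wave packet is the sequence of Fourier coefficients of $\psi$, and $\Vert\W^C_{\psi,f}\Vert_k\asymp\Vert\psi\Vert_{H^k}$.}
\end{Remark}

\noindent{\bf 4.2. The discrete spectrum.}

\smallskip\noindent
We discard from $\LL$ the cosets for which $E_C$ is identically zero. The spectrum of the Bernstein center on $L^2(X)^J$ is then the union of the images of the $C_u$. In particular, the real parts of the cuspidal supports of the irreducible representations which are weakly contained in $L^2(X)$ and have $J$-fixed vectors lie in a finite set.

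Let $A$ be the maximal split central torus of $G$. Choose a lattice $\Lambda_Z\subset A$ which maps isomorphically onto a discrete cocompact subgroup of $A/(A\cap H)$, and let $\widehat\Lambda_Z$ be its unitary dual. This lattice acts freely and properly on $X$. So $L^2(X)$ is the direct integral of the spaces $L^2(X,\omega)$, $\omega\in\widehat\Lambda_Z$, of $\omega$-equivariant half-densities which are square integrable modulo $\Lambda_Z$. The components of a compactly supported $f$ are $f_\omega=\sum_a\omega(a)^{-1}af$.

Let $L^2(X,\omega)_\disc$ be the closed span of the irreducible subrepresentations, and let $L^2(X)_\disc$ be the integral of these spaces. Any split torus of $G$-automorphisms of $X$ can be included in this discussion, by taking its product with $G$.

Let $\omega_C(t)$ be the restriction to $\Lambda_Z$ of the central character of $\tau\otimes t$, for $t\in C_u$. Let $\LL_\disc$ be the set of $C\in\LL$ whose dimension is the rank of $\Lambda_Z$.

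\begin{Corollary}\label{ds}
For $C\in\LL_\disc$, the map $\omega_C:C_u\to\widehat\Lambda_Z$ is a finite covering. For every $\omega\in\widehat\Lambda_Z$ and every compactly supported $f\in L^2(X)^J$,
$$\Vert(f_\omega)_\disc\Vert^2=\sum_{C\in\LL_\disc}\frac1{\deg\omega_C}\sum_{\omega_C(t)=\omega}\langle E_C(t)f,f\rangle .$$
The orthogonal projection onto $L^2(X)^J_\disc$ is given on $\CC(X)^J$ by $f\mapsto\sum_{C\in\LL_\disc}\W^C_{1,f}$. It is a continuous endomorphism of $\CC(X)^J$.
\end{Corollary}
\dem
Fix $\s$. An element $a\in\Lambda_Z$ acts through the Bernstein center, by the central character. It acts unitarily, so $\omega_C$ takes values in $\widehat\Lambda_Z$. For $z\in\C[T]^\Gamma$, the image of $z\mu_{f,f}$ on $\widehat\Lambda_Z$ has Fourier coefficients $\langle azf,f\rangle$. It is therefore the measure $\langle zf_\omega,f_\omega\rangle\,d\omega$.

Taking $z=1$, we see that the image of each $\omega_C$ has positive measure. As $\omega_C$ is a translate of a homomorphism, it is surjective. Integration along its fibers, for their invariant probability measures, gives
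$$\langle zf_\omega,f_\omega\rangle=\sum_{C\in\LL_\s}\int_{\omega_C^{-1}(\omega)}z(t)\,\langle E_C(t)f,f\rangle .$$
This holds for every $\omega$, since both sides are continuous. By the Stone--Weierstrass theorem, the right side describes the spectral measure of $f_\omega$. Its atoms come exactly from the finite fibers, that is, from $\LL_\disc$.

The atomic part of $L^2(X,\omega)^J$ is its discrete part, because an eigenvector of the Bernstein center generates a unitary representation of finite length. This proves the formula. Integration over $\omega$ identifies the projection, and Theorem \ref{main} (ii) gives its continuity. \qed

Thus the discrete spectrum at level $J$ consists of constituents of finitely many families of representations induced from $\tau\otimes t$, $t\in C_u$. In each family $C$ is a translate of a torus of unramified characters, and it is a finite cover of the torus of central characters. These are the toric families of the Discrete Series Conjecture (\cite{SV}, Section 9.4).

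\section{Some properties of Bernstein maps}

In this section $G$ is split, and $X$ is the set of points of a wavefront spherical variety under the conventions of \cite{SV}. Let $X_\Theta$ be a boundary degeneration and $A_\Theta$ its torus of automorphisms. Choose a cocharacter $\eta$ of $A_\Theta$ which moves points towards the corresponding orbit at infinity. Put $a=\eta(\varpi)$, and let $U$ be the unitary operator on $L^2(X_\Theta)^J$ with $U1_y=1_{ay}$. After replacing $\eta$ by a multiple, we have the following facts from \cite{SV}.

\smallskip
(a) (Section 2.7.) The space $X_\Theta$ is parabolically induced from a homogeneous space of a Levi subgroup $L$, and $\eta$ acts through the center of $L$.

(b) (Sections 4 and 5.1.) There is a $G$-map $e_\Theta:C_c^\infty(X_\Theta)\to C_c^\infty(X)$ given near infinity by the volume preserving exponential map on $J$-orbits. The local structure theorem provides an algebraic isomorphism $\theta$ from the open Borel orbit of $X_\Theta$ to that of $X$ which represents this map: for each $y$ in the open orbit, $e_\Theta1_{\eta(b)y}=1_{\theta(\eta(b)y)}$ when $|b|$ is small enough.

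(c) (Theorem 11.1.2.) The Bernstein map is the bounded $G$-map $\iota_\Theta:L^2(X_\Theta)\to L^2(X)$ such that $\Vert(\iota_\Theta-e_\Theta)U^n1_y\Vert_0\to0$ as $n\to+\infty$, for all $J$ and $y$. It is constructed there under the Discrete Series Conjecture, for which see Corollary \ref{ds}.

\begin{Theorem}\label{bern}
The maps $\iota_\Theta$ and $\iota_\Theta^*$ are bounded on $J$-invariants for every norm $\Vert\cdot\Vert_k$, $k\ge0$. In particular they restrict to continuous maps between $\CC(X_\Theta)$ and $\CC(X)$.
\end{Theorem}
\dem
By Lemma \ref{op}, it suffices to show that the matrix of $\iota_\Theta$ is constructible.

We first draw two consequences of (a). As the flag variety is compact, $\eta(1+\varpi^N\OO)$ acts trivially on $X_\Theta/J$ for some $N$. Next, the Bernstein center of $G$ acts on an induced representation through that of $L$. So on the $\s$-component of $C_c^\infty(X_\Theta)^J$ we have $P(U)=0$, where $P(u)=\prod_i(u-\xi_i)$ for a finite $\Gamma$-stable family of units $\xi_i$ of $\C[T]$. These units are monomials.

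\smallskip\noindent{\bf The matrix of $e_\Theta$.}
Write $u^{-n}\equiv\sum_{l<\deg P}c_{l,n}u^l$ modulo $P$, with $c_{l,n}\in\C[T]^\Gamma$. The sequence $n\mapsto c_{l,n}$ satisfies the recurrence with roots $\xi_i^{-1}$. By Lemma \ref{rec}, $c_{l,n}=\sum_\la c_l(n,\la)z_\la$ with $c_l$ constructible. Let $y$ be in the open Borel orbit. By (b), the value at $x$ of the $\s$-component of $e_\Theta1_y$ equals
$$\sum_l\sum_\la c_l(n,\la)\,\big(z_\la1_{\theta(\eta(b\varpi^l)y)}\big)(x)$$
for all large $n$ and all $b\in\varpi^n(1+\varpi^N\OO)$. Average this expression over these $b$. By Proposition \ref{moments} and Lemma \ref{stable}, the result is constructible in $(x,y,n)$. It is eventually constant in $n$, so its limit is a telescoping sum with finitely many terms, and is constructible in $(x,y)$. Averaging over $yJ$ removes the restriction on $y$, since the complement of the open orbit is negligible. Summing over $\s$, we see that the matrix of $e_\Theta$ is constructible.

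\smallskip\noindent{\bf The matrix of $\iota_\Theta$.}
By Proposition \ref{toric} and density, every $\mu_{f,f'}$ is absolutely continuous with respect to $\sum d_Ct$. Fix $C\in\LL_\s$. For $n\in\Z$, let $h_n$ and $h'_n$ be the densities on $C^\circ$ of $\mu_{f,1_x}$, for $f=\iota_\Theta U^n1_y$ and $f=e_\Theta U^n1_y$ respectively. Then
$$h'_n=\sum_{x'\in X/J}E_C(\cdot\,;x,x')\,(e_\Theta1_{a^ny})(x')$$
is a finite sum. For fixed $n$, it is smooth and has constructible moments in $(x,y)$.

Let $S$ be the shift in $n$. We have $P(S)h=P(S)h'=0$. In $L^1(C_u)$, the sequence $h$ is bounded, and $h_n-h'_n\to0$ as $n\to+\infty$ by (c). Each $|\xi_i|$ is constant on $C_u$. Write $P=P_0P_1$, where $P_0$ collects the roots of modulus one. If $|\xi|\neq1$, then $S-\xi$ is injective on bounded two-sided sequences. If $|\xi|=1$, it is injective on sequences tending to $0$ at $+\infty$. Hence
$$P_0(S)h=0,\qquad P_1(S)h=P_1(S)h'.$$
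The resultant $R$ of $P_0$ and $P_1$ can be written $V_0P_0+V_1P_1$ with $V_i\in\C[T][u]$. Therefore $Rh_0=(V_1(S)P_1(S)h')_0$. Now $R$ is a unit times a product of binomials, and it has no zero on $C_u$. So $h_0$ is smooth, and it has constructible moments by Lemma \ref{div}. Finally, $(\iota_\Theta1_y)(x)$ is the sum over all $C$ of the integrals $\int h_0\,d_Ct$. \qed

The scattering theorem (\cite{SV}, Theorem 7.3.1), proved under a generic injectivity condition, states that
$$\iota^*=\bigoplus_\Theta c(\Theta)^{-1/2}\iota^*_{\Theta,\disc}:\ L^2(X)\longrightarrow\Big(\bigoplus_\Theta L^2(X_\Theta)_\disc\Big)^{\rm inv}$$
is a unitary isomorphism. Here $c(\Theta)$ is a positive integer, $\iota^*_{\Theta,\disc}$ is $\iota_\Theta^*$ followed by the projection to the spectrum which is discrete modulo $A_\Theta$, and ``inv'' denotes the invariants of the scattering operators. The next statement is the Paley--Wiener isomorphism of \cite{DHS}, without their hypothesis of strong factorizability.

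\begin{Corollary}
Whenever the scattering theorem holds for $X$, the map $\iota^*$ restricts to a topological isomorphism of $\CC(X)$ onto the space of invariant families whose components lie in the $\CC(X_\Theta)$.
\end{Corollary}
\dem
The Schwartz space of $X_\Theta$ is the same for $G$ and for $G\times A_\Theta$. Indeed, an open subgroup of $A_\Theta$ acts trivially on $X_\Theta/J$, as in the preceding proof, and a compact generating set of $A_\Theta$ changes $r$ by a bounded amount. By Corollary \ref{ds} and Theorem \ref{bern}, both $\iota^*$ and its adjoint are continuous on Schwartz spaces. On invariant families the adjoint is the inverse. \qed

\section{Families of type I on symmetric spaces}

We now adopt the setting of \cite{DH}. The characteristic of $\F$ is only assumed to differ from 2, and $\underline H$ is open in the fixed point group of an involution $\sigma$. We give $X=H\backslash G$ an invariant measure, and $\rho$ denotes right translation of functions.

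For a $\sigma$-parabolic subgroup $Q$ with $\sigma$-stable Levi subgroup $L$, let $A_L$ be the maximal $\sigma$-split central torus of $L$. Let $\Lambda_Q^-$ be the set of values at $\varpi$ of the cocharacters of $A_L$ on which all roots of $Q$ have absolute value at most one. We use two facts collected in \cite{DH}, Sections 2.2, 3.1 and 3.2.

\smallskip
(A) There is a finite set $\mathcal P$ of minimal $\sigma$-parabolic subgroups with the following property. For each compact open subgroup $J$, the space $X$ is a finite union of {\em sectors} $\bigcup_{n\in\N^l}Ha^ngJ$. Here $g\in G$, $a^n=a_1^{n_1}\cdots a_l^{n_l}$, and the $a_i$ are independent elements of $\Lambda_P^-$ for some $P\in\mathcal P$. For fixed $g$ and $a\in\Lambda_P^-$, the volume of $HagJ$ is comparable to $\delta_P(a)^{-1}$, and this orbit tends to infinity with $a$. A $J$-invariant function $f$ is a Schwartz function if and only if $\delta_P(a^n)^{-1/2}f(Ha^ng)$ is rapidly decreasing in $n$ on each sector. In characteristic zero this is the space of 2.1, since $1+r\asymp1+|n|$ on a sector.

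(B) An element $a\in\Lambda_P^-$ determines a $\sigma$-parabolic subgroup $Q\supset P$, with $a\in A_L$. Its Levi subgroup $L$ has the roots $\alpha$ with $|\alpha(a)|=1$. Given $J$, there is $j_0$ such that the constant term $f_Q$ of any $J$-invariant function $f$ generating an admissible representation satisfies
$$f(Hba^j)=\delta_Q(ba^j)^{1/2}f_Q(ba^j),\qquad b\in\Lambda_P^-,\ j\ge j_0 .$$

Let $(F_x)$ be a family of type I (\cite{DH}, Definition 3.5), parametrized by a compact torus $\T$. We need the following parts of the definition. The $F_x$ are invariant under a common $J$, generate admissible representations, and depend smoothly on $x$. For each $Q$ and $a\in\Lambda_Q^-$, there are finitely many monomials $\xi_i(x)=c_ix^{m_i}$, with $|c_i|\le1$, such that
\begin{equation}\label{typeI}
\prod_i\big(\rho(a)-\xi_i(x)\big)\,(\rho(g)F_x)_Q=0,\qquad g\in G,\ x\in\T .
\end{equation}

\begin{Theorem}\label{crit}
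Let $F$ be a family of type I, let $\psi\in C^\infty(\T)$, and put $\W_{\psi,F}=\int_\T\psi(x)F_x\,dx$. The following are equivalent.\\
(i) $\W_{\psi,F}\in\CC(X)$.\\
(ii) $\W_{\psi,F}\in L^2(X)$.\\
(iii) For all $P\in\mathcal P$, $a\in\Lambda_P^-\setminus\{1\}$ and $g\in G$,
$$\lim_{j\to+\infty}\delta_P(a)^{-j/2}\,\W_{\psi,F}(Ha^jg)=0 .$$
On the space of $\psi$ satisfying these conditions, $\psi\mapsto\W_{\psi,F}\in\CC(X)$ is continuous for the $C^\infty$ topology.
\end{Theorem}
\dem
By (A), (i) implies (ii). Also by (A), $\delta_P(a)^{-j}|\W_{\psi,F}(Ha^jg)|^2$ is at most a constant times the integral of $|\W_{\psi,F}|^2$ over $Ha^jgJ$. So (ii) implies (iii).

Assume (iii) and fix a sector. Put
$$u_x(n)=\psi(x)\,\delta_P(a^n)^{-1/2}F_x(Ha^ng),\qquad W(n)=\int_\T u_x(n)\,dx$$
for $n\in\N^l$, and extend by zero to $\Z^l$. Let $Q$ be attached to $a_i$ by (B). When $n_i$ exceeds a fixed bound,
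$$u_x(n)=\psi(x)\,\delta_{P\cap L}(a^n)^{-1/2}(\rho(g)F_x)_Q(a^n).$$
Since $\delta_{P\cap L}(a_i)=1$, (\ref{typeI}) shows that $u_x$ satisfies the hypothesis of Lemma \ref{rec}, with all roots of modulus at most one. Thus $W(n)=\sum_sb(s)\kappa(s,n)$, where $\kappa$ is constructible, of polynomial growth and independent of $\psi$, and $b$ is rapidly decreasing and depends continuously on $\psi$.

Let $n\in\Z^l$ and $v\in\Z^l\setminus\{0\}$. Either $n+jv$ lies outside $\N^l$ for all large $j$, or $v\in\N^l$ and $n+jv$ lies in $\N^l$ for all large $j$. In the second case apply (iii) to $a^v$ and $a^ng$. In both cases $W(n+jv)\to0$. Lemma \ref{rays} now gives (i) and the continuity. \qed

\begin{Remark}{\rm
Theorem 4.6 of \cite{DH} is a special case. Let $F$ be of type II', and let $Q$ be attached to $a\neq1$. By \cite{DH}, Definition 4.4, the weak part of $(\rho(g)F_x)_Q(a^j)$ is a finite sum of terms $b(x)c^j(s.\chi_x)(a)^j$, with $b$ smooth and $|c|=1$. The character $x\mapsto(s.\chi_x)(a)$ of $\T$ is nontrivial, because $a\in s.A_M$ in the notation there. So the integrals of these terms against $\psi$ tend to zero. The remaining part satisfies a recurrence whose roots have constant moduli less than one, and tends to zero uniformly in $x$. Hence (iii) holds for every $\psi$.

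The criterion also decides cases outside type II'. For the zonal spherical functions of $PGL_2(\F)$, with Satake parameter $\mathrm{diag}(x,x^{-1})$, condition (iii) reads $\psi(1)=\psi(-1)=0$.}
\end{Remark}

\begin{Remark}{\rm
Some condition on the exponents is needed. Take $G=\F^\times$, $\sigma(y)=y^{-1}$, $H=\{1\}$, and the smooth family of unitary characters $y\mapsto\exp(i\,\mathrm{val}(y)(\cos\theta_1+\cos\theta_2))$. Its wave packet for $\psi=1$ is the square of the Bessel function $J_0(\mathrm{val}(y))$. This is square integrable and is not rapidly decreasing.}
\end{Remark}

\section{Appendix: constructible functions on lattices}

We write $(S_vf)(n)=f(n+v)$. We shall use the following standard fact about a sum $\sum g_im^{k_i}c_i^m$ with distinct pairs $(k_i,c_i)$. If it tends to $0$ as $m\to+\infty$, then $g_i=0$ whenever $|c_i|\ge1$. If it has polynomial growth, then $g_i=0$ whenever $|c_i|>1$. For real bases, part (i) of the first Lemma is well known (cf. \cite{CGH}, Section 2.1).

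\begin{Lemma}\label{sum}
(i) If $f(s,n)$ is constructible on $\Z^a\times\Z^b$ and $\sum_n|f(s,n)|<\infty$ for all $s$, then $\sum_nf(s,n)$ is constructible.\\
(ii) If $f(s,n)$ is constructible on $\Z^a\times\Z$ and tends to $0$ as $n\to+\infty$ for each $s$, there are $A,\ep>0$ with $|f(s,n)|\le Ae^{A|s|-\ep n}$ for all $s$ and all $n\geq0$.
\end{Lemma}
\dem
By Fubini's theorem we may take $b=1$ in (i). Include $n$ among the forms $L_j$. On a cell write $n=n_0+Nm$. For fixed $s$, the integer $m$ runs over a finite interval or a half-line. The end points are affine functions of $s$ on the cells of some division of $\Z^a$. Moreover $f=\sum g_i(s)m^{k_i}c_i^m$, where the $g_i$ are exponential polynomials and the pairs $(k_i,c_i)$ are distinct. On a half-line, convergence forces $g_i(s)=0$ for the terms which do not decay. Each $m^kc^m$ is of the form $V(m+1)-V(m)$ for an exponential polynomial $V$, which can be chosen to decay if $m^kc^m$ does. This gives (i).

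For (ii), there is $A_0$ such that, if $n\ge A_0(1+|s|)$, the cell of $(s,n)$ contains $(s,n+N\N)$. Only terms with $|c_i|<1$ occur at such points, and the bound follows. For the other $n\geq 0$, use the trivial bound $|f(s,n)|\le ce^{c(|s|+n)}$. \qed

\begin{Lemma}\label{den}
Let $f(s,n)$ be constructible on $\Z^a\times\Z^b$. There is a product $p$ of operators $S_v-c$, with $0\ne v\in\Z^b$ and $c\ne0$, such that $pf(s,\cdot)$ has finite support for every $s$.
\end{Lemma}
\dem
Include the coordinates of $n$ among the $L_j$, and let $l_j$ be the linear part of $L_j$ in the variable $n$. Finitely many lines of $\R^b$ are intersections of kernels of some of the $l_j$, the empty intersection being allowed. On each of them choose a nonzero $v\in N\Z^b$. Choose a monic polynomial $p_v$ with nonzero roots such that $p_v(S_v)$ annihilates all the exponential polynomials defining $f$. Put $p=\prod_vp_v(S_v)$. Let $R$ bound all $|l_j(\sum_vk_vv)|$ for $0\le k_v\le\deg p_v$.

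Fix $s$. Given $n$, consider the $l_j$ for which $|L_j(s,n)|\le R$. There are only finitely many $n$ for which these forms span the dual of $\R^b$. For any other $n$, they all vanish on one of the chosen vectors $v$. Let $n'=n+\sum_{v'\ne v}k_{v'}v'$ with $0\le k_{v'}\le\deg p_{v'}$. No $L_j$ changes sign along the points $(s,n'+kv)$, $0\le k\le\deg p_v$. So these points lie in one cell, and $p_v(S_v)f(s,n')=0$. Hence $pf(s,n)=0$. \qed

\begin{Lemma}\label{rec}
Let $\T$ be a compact torus with characters $x^k$, $k\in\Z^d$. Let $u_x(n)$, $n\in\N^l$, be smooth in $x\in\T$. Let $S_i$ be the shift in $n_i$, and suppose that for each $i$
$$S_i^{j_0}\prod_e(S_i-c_{ie}x^{m_{ie}})\,u_x=0,$$
where the product is finite and $c_{ie}\in\C^\times$. Extend $u_x$ by zero to $\Z^l$. Then
$$\int_\T x^ku_x(n)\,dx=\sum_{k',n'}b(k',n')\,\kappa(k+k',n-n').$$
Here $\kappa$ is constructible and depends only on the $c_{ie}$ and $m_{ie}$, while $b$ is rapidly decreasing and depends continuously on finitely many of the functions $x\mapsto u_x(n)$. If these functions are Laurent polynomials, $b$ has finite support. If all $|c_{ie}|\le1$, then $\kappa$ has polynomial growth.
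\end{Lemma}
\dem
The recurrences show that the formal series
$$\prod_{i,e}(1-c_{ie}x^{m_{ie}}y_i)\ \sum_nu_x(n)y^n$$
is a polynomial in $y$ of bounded degree. Write it as $\sum b(k',n')x^{k'}y^{n'}$, and divide by the product using geometric series. We obtain the formula, with $\kappa(k,n)$ the sum of $\prod c_{ie}^{h_{ie}}$ over the families $h_{ie}\in\N$ such that $\sum_eh_{ie}=n_i$ for all $i$ and $k+\sum h_{ie}m_{ie}=0$. It is constructible by Lemma \ref{sum} (i), and the number of terms is polynomially bounded in $n$. \qed

\begin{Lemma}\label{rays}
Let $\kappa$ be a constructible function of polynomial growth on $\Z^a\times\Z^l$, let $b$ be rapidly decreasing on $\Z^a$, and put $W(n)=\sum_sb(s)\kappa(s,n)$. Suppose that $W(n+iv)\to0$ as $i\to+\infty$, for all $n$ and all $v\ne0$ in $\Z^l$. Then $W$ is rapidly decreasing. Each seminorm $\sup_n(1+|n|)^k|W(n)|$ is bounded by a continuous seminorm of $b$ which depends only on $k$ and $\kappa$.
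\end{Lemma}
\dem
Take $N$, $L_j$ and $l_j$ for $\kappa$ as in the proof of Lemma \ref{den}. By compactness of the sphere, it suffices to prove the bounds in a conical neighborhood of a given $u\in\R^l\setminus\{0\}$. Changing signs, assume that all $l_j(u)\ge0$. The set $I=\{j\mid l_j(u)>0\}$ is not empty. As the forms are rational, there is $v\in N\Z^l$ with $l_j(v)>0$ for $j\in I$ and $l_j(v)=0$ for $j\notin I$. For small $\eta>0$, the convex cone
$$\Omega=\{n\mid l_j(n)\ge\eta|n|\text{ for all }j\in I\}$$
contains $u$ and $v$ in its interior.

There is $\ep>0$ such that, for large $n\in\Omega$ and $|s|\le\ep|n|$, the points $(s,n+iv)$ with $i\ge-\ep|n|$ lie in one cell. Indeed, on these points $L_j$ is positive for $j\in I$ and constant for $j\notin I$. On this half-line, $\kappa$ is annihilated by $p(S_v)$ for a monic polynomial $p$ independent of $s$ and $n$. By polynomial growth we may remove from $p$ the roots of modulus greater than one. Write $p=p_0p_1$, where the roots of $p_0$ have modulus one and those of $p_1$ have modulus less than one.

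The sequence $i\mapsto p_0(S_v)\kappa(s,n+iv)$ is annihilated by $p_1$. Its initial values, near $i=-\ep|n|$, are polynomially bounded in $|n|$. Its value at $i=0$ is therefore $O(e^{-\ep'|n|})$ for some $\ep'>0$, uniformly in $s$. The terms with $|s|>\ep|n|$ give a rapidly decreasing contribution, by the decay of $b$. So $p_0(S_v)W$ is rapidly decreasing on $\Omega$.

We now remove the factors of $p_0$ one at a time. Suppose that $W'(n+iv)\to0$ for all $n$, that $|c|=1$, and that $W''=(S_v-c)W'$ is rapidly decreasing on $\Omega$. For $n\in\Omega$,
$$W'(n)=-\sum_{i\ge0}c^{-i-1}W''(n+iv).$$
Here $n+iv\in\Omega$, and $|n+iv|$ is at least a positive constant times $|n|+i$. So $W'$ is rapidly decreasing on $\Omega$. After finitely many steps we reach $W$. All the bounds used are given by continuous seminorms of $b$. \qed

\end{document}
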